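\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\cA{\mathcal{A}}
\def\E{\mathbb{E}}

\numberwithin{equation}{section}

\newtheorem{cor}{COROLLARY}[section]
\newtheorem{prop}[cor]{PROPOSITION}
\newtheorem{lem}[cor]{LEMMA}

\theoremstyle{definition}
\newtheorem{theorem}{THEOREM}

\begin{document}
\title{\bf A lower-bound sieve with sifting limit near $2\kappa$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\bf Abstract:}
We construct a lower-bound sieve whose sifting limit is less than
$2\kappa+\frac16$ in every dimension $\kappa\ge 2$. In dimension two we
obtain the limit $4.042$, in place of the value $4.266\ldots$ of Diamond,
Halberstam and Richert. The weights are differences of Selberg squares, and
the lower bound is given in closed form.

\section{\bf Introduction}

Let $P(z)$ denote the product of the primes $p<z$. Given finitely many
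non-negative numbers $\cA=(a_n)$, we seek a positive lower bound for
\begin{equation}\label{1.1}
S(\cA,z)=\sum_{(n,P(z))=1}a_n .
\end{equation}
For $d\mid P(z)$ write
\begin{equation}\label{1.2}
\sum_{d|n}a_n=g(d)X+r_d ,
\end{equation}
with $X>0$ and $g$ multiplicative, $0\le g(p)<1$. The problem has dimension
$\kappa$ if, for some $L\ge0$ and all $2\le w<w'$,
\begin{equation}\label{1.3}
\prod_{w\le p<w'}(1-g(p))^{-1}\le
\Bigl(\frac{\log w'}{\log w}\Bigr)^{\kappa}\Bigl(1+\frac{L}{\log w}\Bigr).
\end{equation}
Put $V(z)=\prod_{p<z}(1-g(p))$.

A lower-bound sieve of level $D$ is a system of real numbers $\lambda_d$,
supported on $d\mid P(z)$, $d\le D$, such that
\begin{equation}\label{1.4}
\lambda_1=1,\qquad \sum_{d|n}\lambda_d\le 0\quad\text{if } n\mid P(z),\ n>1 .
\end{equation}
It gives $S(\cA,z)\ge X\sum\lambda_dg(d)+\sum\lambda_dr_d$. The sifting limit
$\beta(\kappa)$ is the infimum of those $s$ for which, whenever~\eqref{1.3}
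holds and $z$ is large, some such sieve of level $z^s$ has
$\sum\lambda_dg(d)\gg V(z)$.

One knows that $\beta(\frac12)=1$ and $\beta(1)=2$; see [I], [S]. The value
is not known for any $\kappa>1$. Following Selberg, it is conjectured that
\begin{equation}\label{1.5}
\beta(\kappa)\le 2\kappa .
\end{equation}
The best upper bounds come from two constructions. In both, $\Lambda$ and
$\Lambda_p$ stand for divisor sums of the kind which Selberg squares in his
upper-bound sieve. Ankeny and Onishi [AO] use the weight
\begin{equation}\label{1.6}
1-\sum_{p|n}\Lambda_p(n)^2 ,
\end{equation}
where $\Lambda_p$ involves only the primes below $p$. This gives about $4.42$
in dimension two. By further Buchstab iterations, Diamond, Halberstam and
Richert [DHR], [DH] reach $4.266\ldots$ for $\kappa=2$ and $6.640\ldots$ for
$\kappa=3$. Other iteration rules have been studied by Brady [Br].
Selberg [S] uses instead the weight
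\begin{equation}\label{1.7}
\Lambda(n)^2-\sum_{p|n}\Lambda(n)^2 ,
\end{equation}
and obtains $2\kappa+\frac{19}{36}+o(1)$ as $\kappa\to\infty$. For
$\kappa=3,4$ this method gives $6.520$ and $8.522$ (Franze [F]), which
Blight [Bl] lowers to $6.458$ and $8.47$.

We are going to prove that
\begin{equation}\label{1.8}
\beta(2)\le 4+\tfrac1{24}<4.042,
\end{equation}
\begin{equation}\label{1.9}
\beta(\kappa)<2\kappa+\tfrac16\qquad\text{for every real }\kappa\ge 2 .
\end{equation}
The $\frac16$ may also be replaced by $O(\kappa^{-1/2})$. These bounds improve
on all of the above methods throughout the range $\kappa\ge2$. We do not prove
the conjecture~\eqref{1.5} itself. The precise results are Theorems 2 and 3.

Our weight has the shape
\begin{equation}\label{1.10}
\Lambda(n)^2-\sum_{p|n}\Lambda_p(n)^2 .
\end{equation}
It satisfies the inequality in~\eqref{1.4} as soon as $\Lambda_p(n)=\Lambda(n)$
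whenever $p$ is the \emph{least} prime factor of $n$. Thus, as
in~\eqref{1.6}, we are free to choose how $\Lambda_p$ depends on the primes
below $p$. We use this freedom to shorten $\Lambda_p$ to the length
$\sqrt{D/p}$, while $\Lambda$ is allowed the length $\sqrt D$. In~\eqref{1.7}
all the sums must have length $\sqrt{D/z}$.

\section{\bf A Difference of Squares}

We first work in a continuous model, where a point $t$ stands for a prime of
size $z^t$ and all formulas are exact. Poisson models of the sieve are
familiar from [S] and [Br]. The primes will be restored in Section 4.

Fix $\kappa\ge1$ and $0<\tau<1$. The letters $A,B,C$ denote finite subsets of
$(\tau,1]$. We write $\#A$ for the number of elements of $A$ and $|A|$ for
their \emph{sum}. Let $dA$ be the measure which gives mass $1$ to the empty
set and equals $\prod\kappa\,dt_i/t_i$ on the sets $\{t_1>\dots>t_k\}$. The
subsets of $(t',t]$ have total mass $(t/t')^\kappa$. Hence, with
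$V=\tau^\kappa$, the measure $V\,dA$ is a probability measure, namely the law
of the Poisson process of intensity $\kappa\,dt/t$. We have
\begin{equation}\label{2.1}
\int\sum_{B\subset A}\Phi(B,A\setminus B)\,dA=\iint\Phi(B,C)\,dB\,dC .
\end{equation}

To a bounded function $y$ we attach
\begin{equation}\label{2.2}
\rho(B)=(-1)^{\#B}\int y(B\cup C)\,dC,\qquad
\Lambda(A)=\sum_{B\subset A}\rho(B).
\end{equation}
By~\eqref{2.1} we can invert, getting
$\int\rho(B\cup C)\,dB=(-1)^{\#C}y(C)$. Expand $\Lambda(A)^2$ and call $C$ the
intersection of the two subsets. Then~\eqref{2.1} gives Selberg's
diagonalization
\begin{equation}\label{2.3}
V\int\Lambda(A)^2dA=\int\Bigl(\int\rho(B\cup C)\,dB\Bigr)^2dC=\int y(C)^2dC .
\end{equation}

We need one more rule. Fix $t\in(\tau,1]$, and let $\Phi(B,x)$ be defined for
$\tau\le x\le t$, $B\subset[x,t)$. Suppose it is bounded, and is absolutely
continuous in $x$ with uniformly bounded variation. Then
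\begin{multline}\label{2.4}
\int_{B\subset(\tau,t)}\Phi(B,\tau)\,dB=\Phi(\emptyset,t)\\
+\int_\tau^t\int_{B\subset(x,t)}
\Bigl(\kappa\Phi(B\cup\{x\},x)-x\frac{\partial\Phi}{\partial x}(B,x)\Bigr)
dB\,\frac{dx}{x}.
\end{multline}
To see this, integrate $\partial\Phi/\partial x$ from $\tau$ to the least
element of $B$ (to $t$ if $B$ is empty), and then integrate over $B$.

Now we choose $y$. Let $u>b\ge\frac12$, and let $\Delta(v)$ be a Borel
function with
\begin{equation}\label{2.5}
0\le\Delta(v)\le1,\qquad \Delta(v)=0\quad\text{if } v\le b+1 .
\end{equation}
Put $v(C,t)=(u-|C\cap(t,1]|)/t$. For $C\subset[t,1]$ define
\begin{equation}\label{2.6}
y(C,t)=\exp\Bigl(-\kappa\int_t^1\Delta(v(C,x))\frac{dx}{x}\Bigr)
\prod_{x\in C}\Delta(v(C,x)).
\end{equation}
Thus $0\le y(C,t)\le 1$, and for $C\subset(t,1]$, $v=v(C,t)$ we have
\begin{equation}\label{2.7}
y(C\cup\{t\},t)=\Delta(v)y(C,t),\qquad
t\frac{\partial y}{\partial t}(C,t)=\kappa\Delta(v)y(C,t),
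\end{equation}
the latter for almost all $t$. Applying~\eqref{2.5} at the least element of
$C$, we find that
\begin{equation}\label{2.8}
y(C,t)\ne0\quad\text{implies}\quad u-|C|>bt .
\end{equation}
Let $\rho$, $\Lambda$ be attached to the function $y(C)=y(C,\tau)$.

By~\eqref{2.4} and~\eqref{2.7}, for every $C\subset[t,1]$,
\begin{equation*}
\int_{B\subset(\tau,t)}y(C\cup B)\,dB=y(C,t).
\end{equation*}
In particular $\rho(\emptyset)=1$. Moreover, for $B\subset(t,1]$,
\begin{equation}\label{2.9}
\begin{aligned}
|\rho(B)|&=\int_{C\subset(t,1]}y(B\cup C,t)\,dC,\\
|\rho(B\cup\{t\})|&=\int_{C\subset(t,1]}y(B\cup C,t)\Delta(v(B\cup C,t))\,dC .
\end{aligned}
\end{equation}
Hence $|\rho(B)|\le1$, by induction on $\#B$. By~\eqref{2.8}, $\rho$ is
supported on $|B|\le u$.

Next we define the squares to be subtracted. For $v>\frac12$ let $Z_t(v)$ be
the mass of the sets $B\subset(\tau,t]$ with $|B|\le t(v-\frac12)$. It is at
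least $1$. For $C\subset(t,1]$, $B\subset(\tau,t]$ and $v=v(C,t)$ put
\begin{equation}\label{2.10}
y_t(C\cup B)=\frac{(1-\Delta(v))\,y(C,t)}{Z_t(v)}
\quad\text{if } y(C,t)\neq 0,\ |B|\le t(v-\tfrac12),
\end{equation}
and put $y_t(C\cup B)=0$ otherwise. Let $\rho_t$, $\Lambda_t$ be attached to
$y_t$. Both $y_t$ and $\rho_t$ are supported on sets of sum at most $u-t/2$.
In~\eqref{2.2} we integrate first over the elements below $t$.
Comparing with~\eqref{2.9} we get $|\rho_t(B)|\le|\rho(B\cap(t,1])|\le1$ for
all $B$, and
\begin{equation*}
\rho_t(B)=\rho(B)+\rho(B\cup\{t\})\qquad\text{if } B\subset(t,1].
\end{equation*}
Therefore $\Lambda(A)=\Lambda_t(A\setminus\{t\})$ if $t$ is the least element
of $A$.

Our weight is
\begin{equation}\label{2.11}
\Theta(A)=\Lambda(A)^2-\sum_{t\in A}\Lambda_t(A\setminus\{t\})^2 .
\end{equation}
When the squares are expanded, a set of $k$ elements arises in
$3^k+k3^{k-1}\le4^k$ ways. We have proved

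\begin{lem}
The weight~\eqref{2.11} has $\Theta(\emptyset)=1$, and $\Theta(A)\le0$ if
$A\neq\emptyset$. It can be written as
\begin{equation}\label{2.12}
\Theta(A)=\sum_{B\subset A}\ell(B),
\end{equation}
where $|\ell(B)|\le4^{\#B}$, and $\ell(B)=0$ unless $|B|\le2u$.
\end{lem}

\section{\bf The Main Term}

Let $\xi=\xi_\kappa$ be the sum of the points of the Poisson process of
intensity $\kappa\,dt/t$ on the whole of $(0,1]$, and let $j(v)$ be the
probability that $\xi\le v$. The sum of the points in $(0,t]$ is distributed
as $t\xi$, and omitting those below $\tau$ decreases it. Hence
\begin{equation*}
Z_t(v)\ge(t/\tau)^\kappa j(v-\tfrac12).
\end{equation*}
By~\eqref{2.1}, \eqref{2.3} and~\eqref{2.10} we deduce that
\begin{multline}\label{3.1}
\int\Theta(A)\,dA\ge\tau^{-\kappa}\int y(C)^2dC\\
-\kappa\int_\tau^1t^{-\kappa}\int_{C\subset(t,1]}
y(C,t)^2\frac{(1-\Delta(v))^2}{j(v-\frac12)}\,dC\,\frac{dt}{t},
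\end{multline}
where $v=v(C,t)$. We estimate the right side by means of a comparison
function.

\smallskip
{\bf Assumption.} The function $f(v)\le1$ is non-decreasing and locally
absolutely continuous for $v>b$, the product $\Delta(v)^2f(v-1)$ is bounded,
and for almost all $v>b$
\begin{equation}\label{3.2}
\frac v\kappa f'(v)+\bigl(1-2\Delta(v)\bigr)f(v)+\Delta(v)^2f(v-1)
\ge\frac{(1-\Delta(v))^2}{j(v-\frac12)} .
\end{equation}
Here $\Delta(v)^2f(v-1)$ means zero if $v\le b+1$.

\smallskip
We apply~\eqref{2.4}, with $t=1$, to
\begin{equation*}
\Phi(C,x)=x^{-\kappa}y(C,x)^2f\bigl((u-|C|)/x\bigr),
\end{equation*}
read as zero when $y(C,x)=0$. This is defined, by~\eqref{2.8}. If $x_0$ is the
least element of $C$, then $y(C,x_0)^2f((u-|C|)/x)$ is monotonic for
$x\le x_0$ and, by the Assumption, uniformly bounded. The remaining factor of
$\Phi$ is uniformly Lipschitz. So $\Phi$ has the regularity required.

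By~\eqref{2.7}, the integrand in~\eqref{2.4} equals
$\kappa x^{-\kappa}y(C,x)^2$ times the left side of~\eqref{3.2} at
$v=v(C,x)$. Hence the double integral in~\eqref{2.4} is at least the term
subtracted in~\eqref{3.1}. Since $f\le1$, the left side of~\eqref{2.4} is at
most $\tau^{-\kappa}\int y(C)^2dC$. Finally $\Phi(\emptyset,1)=f(u)$. This
yields

\begin{prop}
Under~\eqref{2.5} and the Assumption we have
\begin{equation}\label{3.3}
\int\ell(B)\,dB=V\int\Theta(A)\,dA\ge Vf(u).
\end{equation}
\end{prop}

{\bf Remarks:} For $\Delta=0$, equality in~\eqref{3.2} is the equation of the
Ankeny--Onishi lower bound, in the variable $v=s/2$. Our gain comes from
optimizing the quadratic polynomial in $\Delta(v)$.

\section{\bf Return to the Primes}

Let $g$ satisfy~\eqref{1.3}, and suppose for the moment that $g(p)>0$ for all
$p<z$. Take $\tau=V(z)^{1/\kappa}$, so that $V=V(z)$. Divide $(\tau,1]$ into
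consecutive intervals $I_p$, $p<z$, with left endpoints
\begin{equation*}
t_p=\prod_{p\le q<z}(1-g(q))^{1/\kappa},
\end{equation*}
where $q$ runs over primes. For the measure $V\,dA$, the events ``$A$ meets
$I_p$'' are independent and have probabilities $g(p)$. By~\eqref{1.3} and
$\kappa\ge1$,
\begin{equation}\label{4.1}
t_p\log z\ge(\log p)\Bigl(1+\frac L{\log p}\Bigr)^{-1}\ge\log p-L .
\end{equation}

For $d\mid P(z)$ write $B\sim d$ if $B$ meets exactly those $I_p$ with
$p\mid d$. We set
\begin{equation}\label{4.2}
\lambda_d=\frac1{g(d)}\int_{B\sim d}\ell(B)\,dB .
\end{equation}
Let $\pi_n$ be the probability that $A\sim n$. For fixed $B\sim d$, the
probability that $B\cup C\sim n$ is $\pi_n/g(d)$ if $d\mid n$, and is zero
otherwise. So~\eqref{2.1} and~\eqref{2.12} give
\begin{equation*}
\pi_n\sum_{d|n}\lambda_d=V\int_{A\sim n}\Theta(A)\,dA .
\end{equation*}
Thus~\eqref{1.4} follows from Lemma 2.1, and~\eqref{3.3} becomes
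\begin{equation}\label{4.3}
\sum_d\lambda_dg(d)\ge f(u)V(z).
\end{equation}

If $\lambda_d\ne0$, then $\sum_{p|d}t_p\le2u$, so
$d\le z^{2u}e^{L\omega(d)}$ by~\eqref{4.1}. As
$e^{L\omega(d)}\ll d^\varepsilon$, the sieve has level $z^s$ for any fixed
$s>2u$, once $z$ is large. Next, \eqref{1.3} implies
$(1-g(p))^{-1}\le1+L/\log p$, whence
\begin{equation*}
|\lambda_d|\le\prod_{p|d}\frac{(1-g(p))^{-4}-1}{g(p)}
\le\prod_{p|d}4\Bigl(1+\frac L{\log p}\Bigr)^4\ll5^{\omega(d)} .
\end{equation*}

If some $g(p)$ with $p<z$ vanish, we replace them by small positive numbers,
so that~\eqref{1.3} holds with $L+1$. We then let these numbers tend to zero
and take a limit point of the bounded coefficients $\lambda_d$. Writing
\begin{equation*}
R(D)=\sum_{d\le D,\ d|P(z)}5^{\omega(d)}|r_d|,
\end{equation*}
we arrive at

\begin{theorem}
Let $\kappa\ge1$, $u>b\ge\frac12$ and $s>2u$. Suppose that $\Delta$, $f$
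satisfy~\eqref{2.5} and the Assumption. If~\eqref{1.3} holds and $z$ is large
in terms of $L,u,s$, then there is a lower-bound sieve of level $z^s$
satisfying~\eqref{4.3}, and
\begin{equation}\label{4.4}
S(\cA,z)\ge f(u)XV(z)-O\bigl(R(z^s)\bigr).
\end{equation}
The implied constant depends only on $L$. In particular
$\beta(\kappa)\le2u$ if $f(u)>0$.
\end{theorem}

\section{\bf The Function of Ankeny and Onishi}

From now on $\kappa\ge2$. The variable $\xi$ has mean $\kappa$ and Laplace
transform $\exp(-\kappa\int_0^1(1-e^{-wt})t^{-1}dt)$. It is standard (see
[ABT], [DH]) that $j(v)=0$ for $v\le0$, that
\begin{equation}\label{5.1}
j(v)=\frac{e^{-\gamma\kappa}v^\kappa}{\Gamma(\kappa+1)}\quad(0\le v\le1),
\qquad vj'(v)=\kappa\bigl(j(v)-j(v-1)\bigr),
\end{equation}
and that $\phi=j'$ is positive for $v>0$. Thus $\sigma_\kappa(s)=j(s/2)$ is
the function of [AO]. Put
\begin{equation*}
G(v)=\int_0^vj(x)\,dx,\qquad T(v)=\E(\xi-v)_+=G(v)-v+\kappa .
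\end{equation*}
The function $T$ is positive and decreasing, with $T(0)=\kappa$.
Integrating~\eqref{5.1} we get
\begin{equation}\label{5.2}
vj(v)=G(v)+\kappa\bigl(G(v)-G(v-1)\bigr).
\end{equation}

We need to estimate the error in the midpoint rule,
\begin{equation}\label{5.3}
E(v)=G(v)-G(v-1)-j(v-\tfrac12)=\int_0^1K(x)\phi'(v-x)\,dx,
\end{equation}
where $K(x)=\frac12\min(x,1-x)^2$.

We begin with the shape of $\phi$. For $v>1$,
\begin{equation}\label{5.4}
\begin{aligned}
v\phi'(v)&=(\kappa-1)\phi(v)-\kappa\phi(v-1),\\
v\phi''(v)&=(\kappa-2)\phi'(v)-\kappa\phi'(v-1).
\end{aligned}
\end{equation}
Let $m>1$ be the first positive zero of $\phi'$. By the second equation,
$\phi''<0$ at any zero of $\phi'$ in $[m,m+1)$. Hence $\phi'<0$ on $(m,m+1)$.
At the next zero $v$, if there were one, we should have $\phi(v-1)>\phi(v)$,
contrary to the first equation. So $\phi'<0$ on $(m,\infty)$.

The function $\psi=\phi'/\phi$ decreases on $(0,m]$. Indeed
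$\psi(v)=(\kappa-1)/v$ for $v\le1$, while for $1<v<m$
\begin{equation*}
v\psi'(v)=-\psi(v)-\kappa\frac{\phi(v-1)}{\phi(v)}\bigl(\psi(v-1)-\psi(v)\bigr).
\end{equation*}
This is negative just to the right of $1$, and it would be negative at a first
zero of $\psi'$. We draw two consequences for $0<v<m$.

First, $\phi(v-x)\le\phi(v)e^{-\psi x}$ for $x\ge0$, where $\psi=\psi(v)>0$.
Hence~\eqref{5.1} gives
\begin{equation*}
v\le\kappa\frac{1-e^{-\psi}}{\psi}\le\frac{2\kappa}{2+\psi},
\end{equation*}
that is $\kappa\psi\le(\kappa-v)(2+\psi)$. Since $\phi'\le0$ elsewhere, we
have for all $v\ne0$
\begin{equation}\label{5.5}
\kappa\phi'(v)\le M(\kappa-v)_+,\qquad\text{where}\quad
M=M_\kappa=\sup_{v>0}\,\bigl(2\phi(v)+\phi'(v)\bigr).
\end{equation}

Second, $\phi(v)=\int_0^v\psi\phi\ge\psi(v)j(v)$, so $\phi/j$ decreases. By the
same argument $j^2\ge\phi G$. Also, by~\eqref{5.2} and $j\le1$,
\begin{equation*}
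jT\le G+(\kappa-v)j=\kappa\int_0^1(1-x)\phi(v-x)\,dx\le\tfrac12\kappa\phi ,
\end{equation*}
the functions being evaluated at $v$. These combine to give
\begin{equation}\label{5.6}
2G(v)T(v)\le\kappa j(v)\qquad\text{if } v<m .
\end{equation}

Next consider $\kappa=2$, and put $c=\frac12e^{-2\gamma}=0.157618\ldots$. We
have $j(v)=cv^2$ on $[0,1]$ and $(v^{-2}j(v))'=-2v^{-3}j(v-1)$. Hence, on
$[1,2]$,
\begin{equation}\label{5.7}
\begin{gathered}
j(v)=c(4v^2-2v^2\log v-4v+1),\\
\phi(v)=2c(3v-2-2v\log v),\qquad\phi'(v)=2c(1-2\log v).
\end{gathered}
\end{equation}
So $m=\sqrt e$, and $\phi\le\phi(m)<2.6c$. The function $2\phi+\phi'$
increases to $6c$ on $(0,1]$, decreases on $[1,2]$, and is less than $5.2c$
afterwards. Therefore $M_2=6c$. Since $j(v)\le cv^2$ for all $v$, the first
formula in~\eqref{5.7} is a lower bound for $j(v)$ when $v>2$. In particular
$j(3)>0.82$. Using~\eqref{5.2} we find
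\begin{equation}\label{5.8}
\begin{gathered}
j(\tfrac32)=0.3428\ldots,\qquad G(\tfrac32)=0.1758\ldots,\\
j(2)=0.5445\ldots,\qquad G(2)=T(2)=0.3980\ldots,\\
T(3)=j(3)+\tfrac23G(2)-1>0.08 .
\end{gathered}
\end{equation}
The tangent to the convex function $G$ at $\frac32$ has slope greater than
$\frac13$ and is positive at $1$. Using this and the tangent to $T$ at $2$,
we get for all $x$
\begin{equation}\label{5.9}
G_2(x)\ge\tfrac13(x-1),\qquad T_2(2+x)\ge0.398-0.456\,|x|,
\end{equation}
where the subscript shows the dimension.

We compare $T_2$ with the convex function
\begin{equation*}
k(w)=24\int_0^1K(x)(w+x)_+\,dx=
\begin{cases}
w+\frac12&\text{if } w\ge0,\\
w+\frac12+w^4&\text{if } -\frac12\le w\le0,\\
(1+w)_+^4&\text{if } w\le-\frac12 .
\end{cases}
\end{equation*}
We claim that
\begin{equation}\label{5.10}
k(w)\le\tfrac32T_2(2-w).
\end{equation}
For $w\ge0$ this is the first inequality of~\eqref{5.9}. For
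$-\frac12\le w\le0$ we have $k(w)\le\frac12(1+w)$, and the second inequality
gives $T_2(2-w)\ge\frac13(1+w)$. For $-1\le w\le-\frac12$ we have
$k(w)\le\frac1{16}<T_2(3)$. For $w\le-1$ there is nothing to prove.

Now return to any $\kappa\ge2$. The variable $\xi_\kappa$ is the sum of
independent copies of $\xi_2$ and $\xi_{\kappa-2}$. Hence $M_\kappa\le M_2$
and, by Jensen's inequality, $T_\kappa(\kappa-w)\ge T_2(2-w)$. For
$\kappa\ge3$, Fourier inversion also gives
\begin{equation*}
M_\kappa\le\frac1\pi\int_0^\infty(2+x)
\exp\Bigl(-\kappa\int_0^x\frac{1-\cos t}{t}\,dt\Bigr)dx\ll\kappa^{-1/2},
\end{equation*}
because the inner integral is increasing, is $\gg x^2$ for $x\le1$, and equals
$\log x+O(1)$ for $x\ge1$. By~\eqref{5.3} and~\eqref{5.5} we have
$24\kappa E(v)\le Mk(\kappa-v)$. Inserting~\eqref{5.10} we obtain

\begin{lem}
Let $\kappa\ge2$. For all real $v$,
\begin{equation}\label{5.11}
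\kappa E(v)\le\tfrac1{16}M_\kappa T(v).
\end{equation}
Here $M_\kappa\le3e^{-2\gamma}<0.946$ and $M_\kappa\ll\kappa^{-1/2}$.
\end{lem}

\section{\bf The Choice of $f$ and $\Delta$}

Let $a>0$ and $N(v)=v-\kappa-a$. We try
\begin{equation}\label{6.1}
f(v)=\frac{N(v)}{H(v)},\qquad\Delta(v)=\frac{H(v-1)}{H(v)}\qquad(v>b),
\end{equation}
where $H$ vanishes for $v\le b$ and is positive and increasing for $v>b$. Put
$h(v)=H(v)-H(v-1)$. After multiplication by $\kappa H(v)^2$, the
inequality~\eqref{3.2} reads
\begin{equation}\label{6.2}
aH-N\,(vH'-\kappa h-H)\ge\kappa h\Bigl(\frac{h}{j(v-\frac12)}-1\Bigr).
\end{equation}

{\bf Remarks:} For $a=0$ and $H=G$ the left side vanishes, by~\eqref{5.2}. The
right side would vanish too if the midpoint rule were exact, and we should then
get the limit $2\kappa$. This choice makes $y(C)$ asymptotically proportional to
$u-|C|$, which corresponds to the logarithmic weights used with~\eqref{1.7} in
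[S] and [FI]. The parameter $a$ pays for the error~\eqref{5.3}.

\smallskip
We take
\begin{equation}\label{6.3}
H(v)=(G(v)-a)_+,
\end{equation}
so that $b$ is defined by $G(b)=a$. For $v>b$ we have $H-N=T>0$. Hence $f<1$
and $H^2f'=H-Nj>0$. The product $\Delta(v)^2f(v-1)$ equals
$H(v-1)N(v-1)/H(v)^2$, which is bounded. So only~\eqref{6.2} and the condition
$b\ge\frac12$ remain to be checked.

Put $\eta=(a-G(v-1))_+$. Then
\begin{equation}\label{6.4}
h=j(v-\tfrac12)+E-\eta ,
\end{equation}
and $vH'-\kappa h-H=a+\kappa\eta$ by~\eqref{5.2}. Thus~\eqref{6.2} becomes
\begin{equation*}
aT-\kappa N\eta\ge\frac{\kappa h}{j(v-\frac12)}(E-\eta).
\end{equation*}
If $\eta>0$, then $h=H$, and so $h/j(v-\frac12)\ge H>N$. We may therefore
discard the terms with $\eta$, getting

\begin{lem}
For the choice~\eqref{6.1}, \eqref{6.3}, the inequality~\eqref{3.2} holds at
every $v>\max(b,\frac12)$ for which
\begin{equation}\label{6.5}
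\kappa E(v)\frac{h(v)}{j(v-\frac12)}\le aT(v).
\end{equation}
\end{lem}

Let $a_0=M_\kappa/16$ and $a=\frac{11}8a_0$. By~\eqref{5.11} we have
$E(v)\le a_0<a$ for $v\ge0$. In particular $G(\frac12)=E(\frac12)<a$, so
$b>\frac12$.

In proving~\eqref{6.5} we may suppose $E(v)>0$. Then $v-1<m$,
by~\eqref{5.3}. Using $E<a$, then~\eqref{5.11}, and then~\eqref{5.6} at the
point $v-1$, we get
\begin{equation*}
E-\eta\le E\Bigl(1-\frac\eta a\Bigr)\le\frac{E(v)G(v-1)}{a}
\le\frac{a_0T(v-1)G(v-1)}{a\kappa}\le\frac{a_0}{2a}\,j(v-1).
\end{equation*}
By~\eqref{6.4} this shows that $h(v)\le\frac{15}{11}j(v-\frac12)$. Hence the
left side of~\eqref{6.5} is at most $\frac{15}{11}a_0T(v)$, which is less than
$aT(v)$. The Assumption is verified. We apply Theorem 1 with $u$ close to
$s/2$ and put $\delta=2a$. The result is

\begin{theorem}
Let $\kappa\ge2$ and $\delta=\frac{11}{64}M_\kappa$, so that $\delta<0.163$ and
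$\delta\ll\kappa^{-1/2}$. Then $\beta(\kappa)\le2\kappa+\delta$. More
precisely, let $s>2\kappa+\delta$ and $\varepsilon>0$, and suppose
that~\eqref{1.3} holds. If $z$ is large in terms of $\kappa,L,s,\varepsilon$,
then
\begin{equation}\label{6.6}
S(\cA,z)\ge XV(z)\Bigl(
\frac{s-2\kappa-\delta}{\int_0^s\sigma_\kappa(x)\,dx-\delta}-\varepsilon\Bigr)
-O\bigl(R(z^s)\bigr).
\end{equation}
\end{theorem}

\section{\bf Dimension Two}

Let $\kappa=2$ and $a=\frac1{48}$. For $v>2+a$ we keep the values of $f(v)$
and $\Delta(v)$ given by~\eqref{6.1}, \eqref{6.3}. For $\frac12<v\le2+a$ we
define them by~\eqref{6.1} with $H$ replaced by
\begin{equation}\label{7.1}
H_0(v)=j(v-\tfrac12)+j(v-\tfrac32).
\end{equation}
Now $b=\frac12$. Both expressions for $f$ vanish at $2+a$, so $f$ is
continuous and increasing. The condition~\eqref{2.5} and the boundedness of
$\Delta(v)^2f(v-1)$ are clear. It remains to prove~\eqref{3.2}.

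First let $v<2+a$ and put $w=v-\frac12$. Since $H_0(v)-H_0(v-1)=j(w)$, the
right side of~\eqref{6.2} vanishes. On the left we have $N<0$ and,
by~\eqref{5.1},
\begin{equation*}
vH_0'(v)-2j(w)-H_0(v)=
\begin{cases}
cw(1-w)&\text{if } w\le1,\\
(w-1)\bigl(c(5-2w)-\frac12\phi(w)\bigr)&\text{if } w>1 .
\end{cases}
\end{equation*}
This is non-negative, because $w<1.53$ and $\phi<2.6c$. So~\eqref{6.2} holds.

Before turning to larger $v$ we show that the modification has not decreased
$f$ on $[1+a,2+a]$. There $N\le0$ and $G\ge G(1)=c/3>a$, so it suffices to prove
\begin{equation}\label{7.2}
U(x)=G(x)-H_0(x)\le a\qquad\text{for } 1\le x\le2.03 .
\end{equation}
For $\frac32<x\le2.03$ we have, by~\eqref{5.7},
\begin{equation*}
U''(x)=\phi(x)-4c+4c\log(x-\tfrac12)\le c\bigl(4\log(x-\tfrac12)-1.4\bigr)
\le3c(x-1.9)_+ .
\end{equation*}
From~\eqref{5.2} and~\eqref{5.7} we compute
\begin{equation*}
U(1.65)=(0.12800\ldots)c,\qquad U'(1.65)=(0.00618\ldots)c .
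\end{equation*}
By Taylor's formula, on $[\frac32,2.03]$,
\begin{equation*}
U(x)\le\bigl(0.1281+0.38\cdot0.0062+\tfrac12(0.13)^3\bigr)c<0.1316c<\tfrac1{48}.
\end{equation*}
On $(1,\frac32)$ we have $U''=\phi-2c\ge0$, and $U(1)=c/12$. So~\eqref{7.2}
holds there by convexity.

Finally let $v>2+a$. By what we have just shown, it is enough to
check~\eqref{6.5}. On $[1,\sqrt e]$ the function $\phi'$ is convex and falls
from $2c$ to $0$. Afterwards it is negative. Since $\sqrt e<1.65$, we have
$\phi'(x)\le2c(1.65-x)_+/0.65$ for $x\ge1$, whence
\begin{equation*}
E(v)\le\frac{c}{7.8}\,k(1.65-v).
\end{equation*}
Thus $E(v)\le0$ for $v\ge2.65$. For $2\le v\le2.65$ put
$\theta=(2.65-v)/0.65$. The function $k$ is convex, with $k(-1)=0$ and
$k(-0.35)<0.166$. From this and~\eqref{5.9},
\begin{equation*}
E(v)\le0.0034\,\theta,\qquad T(v)\ge0.398\,\theta .
\end{equation*}
Also $j(v-\frac12)>0.34$, so $h(v)\le1.01\,j(v-\frac12)$ by~\eqref{6.4}. As
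\begin{equation*}
2\cdot1.01\cdot0.0034<0.398/48,
\end{equation*}
the inequality~\eqref{6.5} follows. Theorem 1 now gives

\begin{theorem}
For $\kappa=2$ the bound~\eqref{6.6} holds with $\delta=\frac1{24}$. In
particular $\beta(2)\le4+\frac1{24}$.
\end{theorem}

{\bf Example:} Fix an integer $\kappa\ge2$. From an interval of length $X$
remove $\nu(p)\le\min(\kappa,p-1)$ residue classes modulo each prime $p<z$.
Then $g(p)=\nu(p)/p$ satisfies~\eqref{1.3} with $L$ depending only on $\kappa$,
and $|r_d|\le\kappa^{\omega(d)}$. Hence $R(z^s)\ll z^s(\log z)^{5\kappa}$, and
Theorems 2 and 3 yield

\begin{cor}
Let $z$ be large in terms of $\kappa$. For each prime $p<z$ let at most
$\min(\kappa,p-1)$ residue classes modulo $p$ be given. Then every interval of
length $z^{2\kappa+1/6}$ contains an integer lying in none of these classes.
If $\kappa=2$, the length $z^{4.042}$ suffices.
\end{cor}

\end{document}
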